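\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmno}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remno}{Remarks}

\def\PP{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\co{{\mathcal O}}
\def\ce{{\mathcal E}}
\def\cn{{\mathcal N}}
\def\cs{{\mathcal S}}
\def\cm{{\mathcal M}}
\def\cu{{\mathcal U}}
\def\II{\mathrm{II}}
\def\tx{\tilde x}
\def\hT{\widehat T}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Small degree: the exponential range]{ON MANIFOLDS OF SMALL DEGREE:\\ THE EXPONENTIAL RANGE}
\author{Claude}
\date{Autonomous unpublished manuscript}
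\subjclass[2020]{Primary: 14N25; Secondary: 14M07, 14N05, 14F35.}

\begin{document}

\begin{abstract}
Let $X\subset\PP^n$ be a non-degenerate complex projective manifold of dimension $r$ and degree $d$. We describe $X$ when $d\leq 2^{r/12}$ or $d\leq 2^{r/24-6}n$. It embeds with codimension $b$ in a projective bundle over a manifold of dimension $k$, where $k+b\leq\log_2d$, and it is flat over the base with normal fibres. In particular, if $b_2(X)=1$ then $X$ has codimension at most $\log_2d$. The Barth--Larsen theorem follows in this range, with the codimension replaced by $\log_2 d$ and $\PP^n$ by the projective bundle. Grassmannians show that an exponential restriction on $d$ is necessary. The proof rests on the second fundamental form, Zak's theorems, and a divisibility property of Chern polynomials.
\end{abstract}

\maketitle

\section{Introduction}\label{S0}

Let $X\subset\PP^n$ be a connected, non-degenerate complex projective manifold of dimension $r$, codimension $s=n-r\geq1$ and degree $d$. Ionescu \cite{Io} found a dichotomy for $d\leq n$. Either $b_2(X)=1$ and $X$ is Fano, or $X$ belongs to an explicit list, whose members of large dimension are scrolls and hyperquadric fibrations over $\PP^1$. We show that a dichotomy of this kind persists until the degree becomes exponential in the dimension. Our hypothesis is
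\begin{equation*}
d\leq\max\{2^{r/12},\ 2^{r/24-6}\,n\}.\tag{E}
\end{equation*}
It is weaker than $d\leq n$ as soon as $r\geq144$. Here is a first consequence:
\begin{equation*}
\begin{split}
&\mbox{\it If {\rm (E)} holds and $b_2(X)=1$, then $s\leq\log_2d$,}\\
&\mbox{\it and $\pi_i(\PP^n,X)=0$ for $i\leq r+1-\log_2d$.}
\end{split}\tag{$*$}
\end{equation*}
Complete intersections of hyperquadrics satisfy $s=\log_2d$. Moreover, (E) has the right order of growth. Indeed, the Grassmannian of lines in $\PP^m$ has $b_2=1$, $r=2m-2$ and $d<2^r$, while $s=\binom{m-1}{2}>r$ for $m\geq7$.

The earlier results known to us lie in much lower ranges. Kwak and Park \cite{KP} extended Ionescu's classification to $d\leq n+2$, and posed classification problems for $d\leq n+r+1$ and $d\leq rn+1$. Fedorov \cite{Fe} recently proved the Barth--Ionescu conjecture: if $d\leq r-1$, then $X$ is a complete intersection or the Grassmannian of lines in $\PP^4$. In the direction of $(*)$, Park \cite{Pa} showed that $d\geq s^2/2+2$ when $s\geq 2$ and $r\geq2s+1$. The topological model for $(*)$ is the Barth--Larsen theorem \cite{BL}:
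\begin{equation*}
\pi_i(\PP^n,X)=0\quad\mbox{\it for }i\leq r+1-s.\tag{B-L}
\end{equation*}
Note that no bound on $s$ is assumed in $(*)$.

The condition $b_2=1$ cannot be dropped. For any projective manifold $B$, the degree of the Segre product $B\times\PP^m$ is only polynomial in $m$. Our main result says that fibrations account for all such exceptions:
\begin{equation*}
\begin{split}
&\mbox{\it If {\rm (E)} holds, then $X$ embeds with codimension $b$ in a}\\
&\mbox{\it projective bundle over a manifold $B$, with $b+\dim B\leq\log_2d$.}\\
&\mbox{\it The map $X\to B$ is flat and has normal fibres.}
\end{split}\tag{$**$}
\end{equation*}
The first step towards $(**)$ needs neither smoothness nor (E):
\begin{equation*}
\begin{split}
&\mbox{\it A general point of an irreducible variety of degree $d$ lies on a}\\
&\mbox{\it subvariety of codimension at most $2\log_2d$, whose codimension}\\
&\mbox{\it in its own linear span is at most $\log_2d$.}
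\end{split}\tag{$*\!*\!*$}
\end{equation*}

A manifold satisfying (E) may well have ample canonical class, so the adjunction mapping used in \cite{Io} gives no information. We work instead with the second fundamental form. The degree bounds the codimension of its base locus, and a large base locus produces the subvarieties in $(*\!*\!*)$. On a manifold, ``to meet'' is an equivalence relation on these subvarieties. Zak's theorem on linear normality then shows that the general equivalence class has small codimension in its span. The remaining difficulty is to control the limits of these classes, which are singular a priori. We do this by showing that a certain Chern polynomial is divisible by $(1-\lambda)^{\dim B}$.

Several ideas come from earlier work. Applying Zak's theorem on tangencies to rank strata of the conormal variety is the method of Landsberg's rank restriction theorem \cite{La}, to which Corollary~\ref{C3} is close. The incidence count in Proposition~\ref{P2} resembles arguments on the geometric rank of tensors, cf.\ \cite{CM}. Lemma~\ref{L6} adapts the idea of Hartshorne's proof of Barth's theorem \cite{Ha} to singular varieties. Fibration theorems for manifolds swept out by large linear spaces, quadrics and cubics are due to Sato \cite{Sa}, Beltrametti--Ionescu \cite{BI} and Watanabe \cite{Wa}.

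The precise statement is given in Section~\ref{S1} and proved in Section~\ref{S3}.

\section{Statement of the main result}\label{S1}

Let $x$ be a general point of an irreducible variety $X\subset\PP^n$. The tangent vectors $v$ on which the second fundamental form vanishes, $\II_x(v,v)=0$, form the cone $A_x$ of asymptotic directions. We call
$$h=h(X)=r-\dim A_x$$
the {\it asymptotic codimension} of $X$. We have $h\leq s$, and $h=0$ only for linear spaces.

\begin{thmno}
Let $X\subset\PP^n$ be a connected non-degenerate projective manifold over $\CC$, of dimension $r$, codimension $s\geq1$ and degree $d$. Then
$$h\leq\min\{\log_2d,\ 2\log_2(d/s)+10\}.$$
Assume that $r\geq12h$; this holds whenever {\rm (E)} does. Then there are integers $k,b\geq0$ with $k+b=h$, a projective manifold $B$ of dimension $k$, a spanned vector bundle $\ce$ on $B$, and a closed embedding $X\subset\PP(\ce)$ of codimension $b$, such that:
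\begin{enumerate}
\item[(i)] the tautological line bundle restricts to $\co_X(1)$, and the projection $f:X\to B$ is flat; each fibre is an irreducible normal local complete intersection, whose span in $\PP^n$ is the corresponding fibre of $\PP(\ce)$;
\item[(ii)] the degree $\delta$ of the fibres satisfies $\delta\geq2^b$ and $d\geq\binom{r-b}{k}\delta$;
\item[(iii)] $\pi_i(\PP(\ce),X)=0$ for $i\leq r+1-h$;
\item[(iv)] the conditions $k=0$, $b_2(X)=1$ and ``$X$ has Picard number one'' are equivalent, and they imply $s=h\leq\log_2d$.
\end{enumerate}
\end{thmno}

\begin{remno}
(i) Every non-degenerate manifold of Picard number one satisfies
$$d\geq2^{\min\{s,\ r/12\}}.$$
Indeed, either $r\geq 12h$ and $s=h$, or $d\geq2^h>2^{r/12}$.

(ii) Both inequalities in part (ii) are equalities for $\PP^k\times\PP^{r-k}$ and for complete intersections of hyperquadrics. They show that if $d\leq r^A$ and $r$ is large in terms of $A$, then $\dim B\leq A$.

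(iii) By part (iii), $\pi_1(X)\simeq\pi_1(B)$ and $b_i(X)=b_i(B)+b_{i-2}(B)+\cdots$ for $i\leq r-h$. In particular, $X$ has no non-zero holomorphic $p$-forms for $k<p\leq r-h$.

(iv) The dimension of the general fibre is at least $12$ times its codimension in its span. Hartshorne's conjecture \cite{Ha} therefore predicts that it is a complete intersection. We do not prove this; by \cite{Fe} it holds when $\delta<r-k$. Nor do we recover the explicit list of \cite{Io}. The constant $12$ is probably not optimal.
\end{remno}

\section{Conventions and prerequisites}\label{S2}

We work over $\CC$. The points of $\PP^n$ are the lines in a vector space $V$, while $\PP(\ce)$ is taken in Grothendieck's sense. For a linear space $L\subset\PP^n$, we write $\widehat L\subset V$ for the corresponding subspace. The linear span of $Y$ is $\langle Y\rangle$, its secant variety is $\Sec Y$, and $H$ is the hyperplane class. The degree of a $j$-dimensional cycle class $\xi$ is $H^j\cdot\xi$.

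At a smooth point $x\in X$, we denote by $\Theta_x$ the abstract tangent space and by $T_x\subset\PP^n$ the embedded one. The spaces $\hT_x$ form a subbundle $\hT$ of $V\otimes\co$. The quotient $\cn=(V\otimes\co)/\hT$ is the normal bundle twisted by $\co(-1)$. If $\tx$ is a local lifting of $X$ to $V\setminus\{0\}$, then, in local coordinates,
$$\II_x(v,w)=\partial_v\partial_w\tx \bmod \hT_x\ \in\cn_x\qquad(v,w\in\Theta_x).$$
For a variety $G$ other than $X$ we write $T_xG$, $\Theta_xG$, $A_x(G)$. For intersection theory we refer to \cite{Fu}.

Besides Terracini's lemma, we use three known results. Parts (i) and (ii) of the first are due to Zak, and part (iii) to Fulton and Hansen.

\begin{thma}[\cite{Za}, Chapters I--II; \cite{FL}]
Let $X\subset\PP^n$ be a connected non-degenerate manifold of dimension $r$ and codimension $s$.
\begin{enumerate}
\item[(i)] The locus along which a hyperplane is tangent to $X$ has dimension at most $s-1$.
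\item[(ii)] If $\Sec X\neq\PP^n$, then $\dim\Sec X\geq\frac32r+1$.
\item[(iii)] If $\dim\Sec X\leq2r$, then $\Sec X$ is the union of the spaces $T_x$.
\end{enumerate}
\end{thma}

\begin{thmb}[Fulton--Lazarsfeld, \cite{FL}, \S9]
If $Y\subset\PP^m$ is a closed local complete intersection of pure dimension $y$, then $\pi_i(\PP^m,Y)=0$ for $i\leq2y-m+1$.
\end{thmb}

\begin{thmc}[Campana, \cite{Ca}; see also \cite{Ko}, IV.4.16]
Let a projective manifold $X$ be covered by a family of effective cycles. Assume that the parameter space is projective and irreducible, and that the general member is irreducible. Call two points equivalent if they are joined by a connected chain of supports of members. Then there are a dense open set $X^0\subset X$ and a proper morphism $X^0\to B^0$ whose fibres are equivalence classes.
\end{thmc}

\section{Proof of the theorem}\label{S3}

In the first two statements $X$ is allowed to be singular. Together they give $(*\!*\!*)$.

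\begin{lem}\label{L1}
Let $X\subset\PP^n$ be irreducible and non-degenerate, with $s\geq1$. Then $d\geq2^h$ and $d\geq2^{h/2-5}s$.
\end{lem}

\begin{proof}
A general linear section of dimension $h$ is irreducible and non-degenerate, with the same degree and codimension as $X$. Its second fundamental form at a general point is the restriction of $\II_x$ to a general $h$-dimensional subspace of $\Theta_x$. So we may assume that $r=h$ and $A_x=\{0\}$ for general $x$.

Let $W$ be the space of functions on $X$ given by polynomials of degree $\leq1$ in an affine chart; $\dim W=s+h+1$. Choose a transcendence basis $z_1,\dots,z_h\in W$ of $\CC(X)$, with corresponding derivations $\partial_i$. Order $\mathbb N^h$ first by total degree and then lexicographically. Let $\Gamma$ be the set of those $\alpha$ for which $\partial^\alpha:W\to\CC(X)$ is not a $\CC(X)$-linear combination of the $\partial^\beta$, $\beta<\alpha$. Differentiating a relation shows that $\alpha\notin\Gamma$ implies $\alpha+e_i\notin\Gamma$. Thus $\Gamma$ is closed under decreasing coordinates.

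Fix a general point $x$ and translate the $z_i$ so that they vanish there. For $\varphi\neq0$ regular at $x$, let $v(\varphi)$ be the least $\alpha$ with $\partial^\alpha\varphi(x)\neq0$. As $x$ is general, $v(W\setminus\{0\})=\Gamma$; in particular $\#\Gamma=s+h+1$. Let $W^m$ be the span of the $m$-fold products of elements of $W$. Let $\Delta\subset\mathbb R^h$ be the closed convex hull of the points $v(\varphi)/m$, for $m\geq1$ and $0\neq\varphi\in W^m$. It is bounded by B\'ezout's theorem, and $0,e_1,\dots,e_h\in\Gamma$. So the volume formula for Okounkov bodies (\cite{LM}, Proposition~2.1) gives
$$\vol\Delta=\lim_{m\to\infty}\frac{\dim W^m}{m^h}=\frac d{h!}.$$

We claim that $2e_i\in\Delta$ for all $i$. Since $A_x=\{0\}$, there are $w_1,\dots,w_h\in W$, vanishing to order two at $x$, whose quadratic parts $q_1,\dots,q_h$ form a regular sequence. The ring $\CC[z]$ is generated over $\CC[q_1,\dots,q_h]$ by forms of degree $\leq h$. Writing $z_i^{2m}$ accordingly and replacing $q_j$ by $w_j$, we get an element of $W^{m+h}$ with initial form $z_i^{2m}$. Hence $\frac{2m}{m+h}e_i\in\Delta$ for all $m$, and the claim follows. It gives $d\geq2^h$.

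Let $S\subset\{1,\dots,h\}$ have $j$ elements, and put $\Delta_S=\Delta\cap\mathbb R^S$. For each $\alpha\in\Gamma$ with support exactly $S$, the cube $\alpha-[0,1]^S$ has its vertices in $\Gamma$, so it lies in $\Delta_S$. The number of such $\alpha$ is therefore at most $\vol_j\Delta_S$. On the other hand, $\Delta$ contains the convex hull of $\Delta_S$ and the points $2e_i$, $i\notin S$. This gives $d\geq2^{h-j}j!\vol_j\Delta_S$. Summing over $S$ and using $5^j/j!\leq27$, we find
$$s+h+1\leq\frac d{2^h}\sum_{j=0}^h\binom hj\frac{2^j}{j!}\leq\frac{27d}{2^h}\Big(\frac75\Big)^h\leq2^{5-h/2}d.\qedhere$$
\end{proof}

\begin{prop}\label{P2}
Let $X\subset\PP^n$ be irreducible and non-degenerate. A general point of $X$ lies on an irreducible subvariety $F$ with
$$\dim F\geq r-2h,\qquad\dim\langle F\rangle\leq\dim F+h.$$
If $s>h$, we may also require some hyperplane to be tangent to $X$ at the general point of $F$.
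\end{prop}

\begin{proof}
If $s=h$, take $F=X$. Assume $s>h$, and work over the smooth locus of $X$. The set of pairs $(x,v)$ with $v\in A_x$ has an irreducible component of dimension $2r-h$ dominating $X$. The kernel of $\II_x(v,\cdot):\Theta_x\to\cn_x$ contains the Zariski tangent space of $A_x$ at $v$. So this map has constant rank $\leq h$ on a dense open subset $\mathcal A$ of that component. It follows that
$$I=\{(x,v,\eta):(x,v)\in\mathcal A,\ \eta\in\cn_x^*,\ \eta\circ\II_x(v,\cdot)=0\}$$
is a vector bundle over $\mathcal A$ of rank $\geq s-h>0$.

Let $Z$ be the closure of the image of $I$ in the total space of $\cn^*$, which has dimension $n$. Let $\sigma$ be the codimension of $Z$. Since $Z$ dominates $X$ with general fibres of dimension $\geq s-h$, we have $\sigma\leq h$. For general $(x,\eta)\in Z$ we have $\eta\neq0$, and the fibre of $I\to Z$ is contained in the kernel $K$ of the quadratic form $\eta\circ\II_x$. Hence
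$$\dim K\geq(2r-h)+(s-h)-(n-\sigma)=r-2h+\sigma.$$

View $\cn^*$ inside $X\times V^*$, with second projection $\gamma$. Differentiating the equations $\eta(\tx)=\eta(\partial_w\tx)=0$, we see that its tangent vectors $(v,\dot\eta)$ at $(x,\eta)$ are characterised by
\begin{equation}\label{conormal}
\dot\eta(\tx)=0,\qquad\dot\eta(\partial_w\tx)=-\eta(\II_x(v,w))\quad\mbox{for all }w\in\Theta_x.
\end{equation}
So $\ker d\gamma\simeq K$, and this kernel meets the tangent space of $Z$ in dimension $\geq r-2h$. By generic smoothness, $\gamma$ restricts to a submersion from a dense open subset of $Z$ onto a smooth variety $Z^*\subset V^*$, with fibres of dimension $y\geq r-2h$.

The fibre over $\eta\in Z^*$ is identified with a subset of $X$, along which the hyperplane $\eta$ is tangent. By the first equation in \eqref{conormal}, each of its points annihilates the tangent space of $Z^*$ at $\eta$, which has dimension $n-\sigma-y$. So the fibre lies in a linear space of dimension $y+\sigma$. We take for $F$ the closure of a component of such a fibre.
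\end{proof}

\begin{cor}\label{C3}
Let $X\subset\PP^n$ be a connected non-degenerate manifold. If $r\geq2h+s$, then $h=s$. In particular, $r\geq3s-2$ implies $d\geq2^s$.
\end{cor}

\begin{proof}
If $s>h$, Proposition~\ref{P2} and Theorem~A\,(i) give $r-2h\leq s-1$, hence also $r\leq3s-3$. For the last assertion apply Lemma~\ref{L1}.
\end{proof}

From now on, $X$ is as in the theorem and $r\geq12h$.

\begin{prop}\label{P4}
There are a dense open set $X^0\subset X$ and a smooth projective morphism $X^0\to B^0$ with connected fibres, with the following properties. Put $k=\dim B^0$ and $g=r-k$. Every fibre $G$ satisfies $\Sec G=\langle G\rangle$, and $\dim\langle G\rangle=g+b$, where
\begin{equation}\label{apriori}
k\leq2h,\qquad b+2k\leq6h.
\end{equation}
\end{prop}

\begin{proof}
The subvarieties satisfying the inequalities of Proposition~\ref{P2} form countably many irreducible families, so one of these families is dominant. Take its closure in the Chow variety. The supports $F$ of the members cover $X$ and have pure dimension $y\geq r-2h$. Each of them lies in a linear space $L_F$ of dimension $\leq y+h$, because this condition is closed.

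Suppose that $F_2$ meets both $F_1$ and $F_3$. Since $X$ is smooth, $F_1\cap F_2$ and $F_2\cap F_3$ have dimension $\geq2y-r$. Both lie in $L_{F_2}$, and $2(2y-r)\geq y+h$ because $r\geq7h$. So they intersect, and $F_1$ meets $F_3$. Consequently, any two members of a connected chain meet.

Apply Theorem~C, and shrink $B^0$ so that $B^0$ and the morphism are smooth and $\dim\langle G\rangle$ is constant. A fibre $G$ is a union of members, so $k\leq r-y\leq2h$. Take $x,x'\in G$ and members $F\ni x$, $F'\ni x'$. They lie in the manifold $G$ and they meet, so $\dim L_F\cap L_{F'}\geq2y-g$. The space $T_xG\cap L_F$ contains the Zariski tangent space of $F$ at $x$. It therefore has codimension $\leq h$ in $L_F$, and likewise for $x'$. We obtain
$$\dim T_xG\cap T_{x'}G\geq2y-g-2h.$$
By Terracini's lemma,
$$\dim\Sec G\leq3g-2y+2h\leq g+6h-2k\leq\tfrac32g.$$
Theorem~A\,(ii) gives $\Sec G=\langle G\rangle$, whence $b\leq6h-2k$.
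\end{proof}

Note that \eqref{apriori} implies
\begin{equation}\label{room}
g\geq2b+k.
\end{equation}
Let $\delta=\deg G$, and let $\overline B$ be the closure of $B^0$ in the Chow variety of $X$. For $t\in\overline B$, denote by $G_t$ the corresponding $g$-dimensional cycle of degree $\delta$, and by $|G_t|$ its support. The sets $|G_t|$ cover $X$. Each of them lies in some linear space $\Lambda_t$ of dimension $g+b$. We next compute the Chern classes of $\cn$ on these cycles.

\begin{lem}\label{L5}
There is a polynomial $P(\lambda)=\sum p_j\lambda^j$ of degree exactly $b$, with $p_j\geq0$ and $P(1)=\delta$, having the following property. If
$$\frac{P(\lambda)}{(1-\lambda)^k}=\sum_{l\geq0}\nu_l\lambda^l,$$
then $\deg(c_l(\cn)\cap G_t)=\nu_l\delta$ for all $t\in\overline B$ and all $l\leq g$.
\end{lem}

\begin{proof}
The numbers in question do not depend on $t$, so we compute them on a smooth fibre $G$. Let $\cn_G$ be the normal bundle of $G$ in $\langle G\rangle$, twisted by $\co(-1)$. It is spanned, of rank $b$. Put $p_j=\delta^{-1}\deg c_j(\cn_G)\geq0$. The self-intersection formula reads $\sum c_j(\cn_G)H^{b-j}=\delta H^b$, so $P(1)=\delta$. By Theorem~A\,(iii), the tangent spaces of $G$ fill up $\langle G\rangle$. So the section of $\cn_G$ given by a general point of $\langle G\rangle$ has a non-empty zero locus of codimension $b$, and $p_b>0$.

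Since the normal bundle of $G$ in $X$ is trivial, $\hT|_G$ is an extension of $\co_G(-1)^{\oplus k}$ by the analogous bundle for $G$. Therefore $c(\cn|_G)=c(\cn_G)(1-H)^{-k}$.
\end{proof}

\begin{lem}\label{L6}
Let $\xi$ be a cycle class of dimension $j$ on $|G_t|$, and let $0\leq l\leq j-b$. Then $\deg(c_l(\cn)\cap\xi)=\nu_l\deg\xi$.
\end{lem}

\begin{proof}
Consider the refined intersection product in the projective space $\Lambda_t$. It sends two classes on $|G_t|$ to a class on $|G_t|$, by applying the Gysin map of the diagonal of $\Lambda_t$ to their exterior product. Gysin maps commute with Chern classes (\cite{Fu}, Proposition~6.3), and the two pull-backs of $\cn$ to $|G_t|\times|G_t|$ agree on the diagonal. Hence
$$(c_l(\cn)\cap\xi)\cdot G_t=c_l(\cn)\cap(\xi\cdot G_t)=\xi\cdot(c_l(\cn)\cap G_t).$$
These classes have dimension $j-l-b\geq0$. By B\'ezout's theorem and Lemma~\ref{L5}, taking degrees gives $\delta\deg(c_l(\cn)\cap\xi)=\nu_l\delta\deg\xi$.
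\end{proof}

The following proposition is what controls the special members.

\begin{prop}\label{P7}
Let $Y\subset|G_t|$ be irreducible of dimension $y$, and let $L\subset\PP^n$ be a linear space. For general $x\in Y$, put
$$m=r-\dim(L\cap T_x),\qquad u=\dim L+m-r.$$
If $y-b\geq\max\{b+m,\ k+u\}$, then $m\geq k$ and $u\geq b$.
\end{prop}

\begin{proof}
Let $\pi:Y'\to Y$ be the closure of the graph of the rational map $x\mapsto\widehat L+\hT_x$ from $Y$ to a Grassmannian. On $Y'$ we get a subbundle $\mathcal W$ of $V\otimes\co$, containing $\widehat L\otimes\co$ and $\pi^*\hT$ as subbundles. The quotients $\cm=\mathcal W/(\widehat L\otimes\co)$ and $\cu=\mathcal W/\pi^*\hT$ have ranks $m$ and $u$. Since $c(\hT)c(\cn)=1$, we have
\begin{equation}\label{whitney}
c(\pi^*\cn)\,c(\cm)=c(\cu).
\end{equation}
Define
$$M(\lambda)=\sum_j\deg\pi_*(c_j(\cm)\cap Y')\,\lambda^j,\quad U(\lambda)=\sum_j\deg\pi_*(c_j(\cu)\cap Y')\,\lambda^j.$$
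These polynomials have degrees at most $m$ and $u$. They are non-zero, having constant term $\deg Y$.

Let $l\leq y-b$. For $j\leq l$, Lemma~\ref{L6} applies to $c_{l-j}(\cn)$ and the class $\pi_*(c_j(\cm)\cap Y')$, of dimension $y-j$. So the part of degree $l$ of \eqref{whitney} says that $U$ and $M\sum\nu_i\lambda^i$ have the same coefficient of $\lambda^l$. In other words,
$$P(\lambda)M(\lambda)\equiv(1-\lambda)^kU(\lambda)\pmod{\lambda^{y-b+1}}.$$
By hypothesis both sides have degree $\leq y-b$, so they are equal. As $P(1)\neq0$, it follows that $(1-\lambda)^k$ divides $M$ and that $P$ divides $U$.
\end{proof}

\begin{cor}\label{C8}
{\rm (i)} Let $Y\subset|G_t|$ be irreducible, and let $L$ be a linear space of dimension $\leq g+b+e$, where $e\geq0$. If $\dim(L\cap T_x)>g$ for general $x\in Y$, then $\dim Y\leq2b+k+e-2$.

{\rm (ii)} Every irreducible component of $|G_t|$ spans $\Lambda_t$.
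\end{cor}

\begin{proof}
(i) Here $m\leq k-1$ and $k+u\leq b+e+m$. If $\dim Y\geq2b+k+e-1$, Proposition~\ref{P7} would give $m\geq k$.

(ii) Let $Y$ be a component and $L=\langle Y\rangle$. Then $m\leq k$ and $u\leq b$. By \eqref{room}, Proposition~\ref{P7} applies and gives $u\geq b$. Thus $\dim L=u+r-m\geq g+b$.
\end{proof}

\begin{lem}\label{L9}
Let $G$ be a general fibre and $x$ a general point of $G$. Then $A_x(G)=A_x\cap\Theta_xG$ and $b=h(G)\leq h$.
\end{lem}

\begin{proof}
By \eqref{room} and Corollary~\ref{C8}\,(i) with $e=0$, we have $\langle G\rangle\cap T_x=T_xG$. So $\cn_{G,x}$ injects into $\cn_x$, and the second fundamental form of $G$ is the restriction of that of $X$. This proves the first assertion, and it gives $h(G)\leq h$. By \eqref{apriori}, $g-b\geq6h\geq2h(G)$. Now apply Corollary~\ref{C3} to $G\subset\langle G\rangle$.
\end{proof}

\begin{prop}\label{P10}
Let $B$ be the normalization of $\overline B$. Then $B$ is smooth, and $X^0\to B^0$ extends to a morphism $f:X\to B$. There are a spanned bundle $\ce$ on $B$ and an embedding $X\subset\PP(\ce)$ of codimension $b$ for which part {\rm (i)} of the theorem holds.
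\end{prop}

\begin{proof}
Let $Y_1$ and $Y_2$ be irreducible components of $|G_t|$ and $|G_{t'}|$, where $t=t'$ is allowed. We claim that they are equal or disjoint. If not, let $Y$ be a component of $Y_1\cap Y_2$. Then $\dim Y\geq r-2k$, since $X$ is smooth. So $L=\langle Y_1\cup Y_2\rangle$ satisfies
$$\dim L\leq2(g+b)-(r-2k)=g+b+(k+b).$$
The variety $Y_1\cup Y_2$ is singular at each $x\in Y$. Its Zariski tangent space there has dimension $>g$ and lies in $L\cap T_x$. Corollary~\ref{C8}\,(i) with $e=k+b$ gives $r-2k\leq3b+2k-2$. But $b\leq h$ and $k\leq2h$, so $r\leq11h-2$. This contradiction proves the claim.

Any two components of $|G_t|$ meet, since they lie in $\Lambda_t$ and $g\geq b$. Hence $|G_t|$ is irreducible. Two members which meet have the same irreducible support and the same degree, so they coincide. The incidence variety in $X\times\overline B$ thus projects bijectively onto $X$, and so isomorphically, by Zariski's main theorem. We obtain a morphism $X\to\overline B$, which lifts to $f:X\to B$. As the fibres are connected, $B\to\overline B$ is bijective, and we identify the points of these two varieties.

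By Corollary~\ref{C8}\,(ii), $\Lambda_t$ is the only linear space of dimension $g+b$ containing $|G_t|$. So the closed set of pairs $(t,\Lambda_t)$ projects bijectively onto the normal variety $B$, and it is the graph of a morphism to the Grassmannian. The spaces $\widehat\Lambda_t$ therefore form a subbundle $\cs$ of $V\otimes\co_B$. Put $\ce=\cs^*$. The graph of $f$ embeds $X$ in $\PP(\ce)\subset B\times\PP^n$ with codimension $b$, and the tautological bundle restricts to $\co_X(1)$.

The scheme-theoretic fibre $X_t$ is contained in $X\cap\Lambda_t$. Apply Corollary~\ref{C8}\,(i) with $L=\Lambda_t$ and $e=0$. It shows that $X_t$ is smooth of dimension $g$ outside a closed set of dimension at most $2b+k-2\leq g-2$. At a smooth point $x$ of $X_t$, choose a smooth $k$-dimensional germ $\Sigma\subset X$ transversal to $X_t$. The map of complete local rings $\widehat\co_{B,t}\to\widehat\co_{\Sigma,x}$ is surjective. Its source is a domain of dimension $k$, because $B$ is normal, so it is an isomorphism. Thus $B$ is smooth. The equidimensional morphism $f$ is then flat, and its fibres are local complete intersections. They are regular in codimension one, hence normal.
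\end{proof}

\begin{prop}\label{P11}
We have $h=k+b$.
\end{prop}

\begin{proof}
Let $G=X_t$ be a general fibre and $x$ a general point of $G$. By Lemma~\ref{L9}, $\dim A_x\cap\Theta_xG=g-b$. It is therefore enough to prove that $\dim(A_x\setminus\Theta_xG)<r-h$.

Fix a tangent vector $\tau\neq0$ to $B$ at $t$. Differentiating local sections of $\cs$ along $\tau$ defines a linear map $\phi:\cs_t\to V/\cs_t$; call its rank $e$. Near any point of $G$, use local coordinates in which $f$ is a linear projection. Let $v$ be a constant vector field with $df(v)=\tau$, and let $w$ be tangent to $G$. Since $\tx$ is a section of $f^*\cs$, we have along $G$
\begin{equation}\label{phi}
\partial_v\tx\equiv\phi(\tx),\qquad\partial_w\partial_v\tx\equiv\phi(\partial_w\tx)\pmod{\cs_t}.
\end{equation}
Let $\widehat L\subset V$ be the inverse image of $\phi(\cs_t)$, so that $\dim L=g+b+e$. By the first relation, $\dim(L\cap T_{x'})>g$ for all $x'\in G$. Corollary~\ref{C8}\,(i) gives
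$$e\geq g-2b-k+2.$$

Now work at $x$, modulo $\cs_t+\hT_x$. For $w\in\Theta_xG$, the second relation in \eqref{phi} gives
$$\II_x(v+w,v+w)\equiv\II_x(v,v)+2\phi(\partial_w\tx).$$
The vectors $\partial_w\tx$ form a subspace of codimension $b+1$ in $\cs_t$, and $(\cs_t+\hT_x)/\cs_t$ has dimension at most $k$. So the right-hand side is an affine function of $w$, whose linear part has rank at least
$$e-(b+1)-k\geq g-3b-2k+1.$$
Hence the part of $A_x$ lying over $\tau$ has dimension at most $3b+2k-1$. Letting $\tau$ vary, we get
$$\dim(A_x\setminus\Theta_xG)\leq3b+3k-1\leq9h-1<r-h.\qedhere$$
\end{proof}

\begin{lem}\label{L12}
We have $d\geq\binom{r-b}{k}\delta$.
\end{lem}

\begin{proof}
Let $G$ be a smooth fibre. Let $J$ be the $\PP^1$-bundle over $G\times X$ whose fibre over $(x,x')$ is the line of points $[\alpha\tx:\beta\tx']\in\PP^{2n+1}$. It has dimension $g+r+1$, and it maps birationally onto the ruled join of $G$ and $X$, of degree $\delta d$. The $n+1$ components of $\alpha\tx-\beta\tx'$ are sections of the hyperplane bundle. Their zero scheme is the copy of $G$ formed by the points $[\tx:\tx]$, with normal bundle $\hT(1)|_G$. By \cite{Fu}, Proposition~4.4,
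$$\delta d\geq\int_G(1+H)^{g+r+1}c(\hT(1))^{-1}.$$
We have
$$c(\hT(1))^{-1}=c(\cn(1))(1+H)^{-n-1}=\sum_lc_l(\cn)(1+H)^{-r-1-l}.$$
So the integral equals $\delta(\nu_0+\dots+\nu_g)$. This last sum is the coefficient of $\lambda^g$ in $P(\lambda)(1-\lambda)^{-k-1}$. By Lemma~\ref{L5},
$$d\geq\sum_{j=0}^bp_j\binom{r-j}{k}\geq\binom{r-b}{k}P(1)=\binom{r-b}{k}\delta.\qedhere$$
\end{proof}

It remains to put these results together.

The upper bound on $h$ is Lemma~\ref{L1}. Let us check that (E) implies $r\geq12h$. This is clear if $d\leq2^{r/12}$, so suppose that $d\leq2^{r/24-6}n$. If $s\geq r$, then $d/s\leq2^{r/24-5}$, and $h\leq r/12$. If $s<r$, then $d\leq2^{r/24-5}r\leq2^{r/12}$, and we are back in the first case.

Assume now $r\geq12h$. Propositions~\ref{P10} and~\ref{P11} give $B$, $\ce$, the equality $k+b=h$ and part (i). Part (ii) follows from Lemma~\ref{L12}, and from Lemma~\ref{L1} applied to $G$, since $h(G)=b$.

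To prove (iii), put $N=r+1-h=g-b+1$. By Theorem~B, $\pi_i(\Lambda_t,X_t)=0$ for $i\leq N$ and every $t\in B$. In particular, the fibres of $f$ are connected and simply connected. As $f$ is proper, any covering space of $X$ is then trivial over the inverse image of a small neighbourhood of any $t\in B$, and so descends to $B$. Hence $\pi_1(X)\simeq\pi_1(B)\simeq\pi_1(\PP(\ce))$.

Let $(\widetilde P,\widetilde X)$ be the pull-back of the pair $(\PP(\ce),X)$ to the universal cover of $B$. Both spaces are simply connected. We have $H^i(\Lambda_t,X_t;\mathbb Q/\mathbb Z)=0$ for $i\leq N$ and all $t$. By proper base change and the Leray spectral sequence, $H^i(\widetilde P,\widetilde X;\mathbb Q/\mathbb Z)=0$ for $i\leq N$. So the integral homology of the pair vanishes in the same range, and the relative Hurewicz theorem gives (iii).

Finally, if $k=0$, then $\PP(\ce)=\PP^n$ and $s=b=h$. In this case $b_2(X)=1$ by (iii), so $X$ has Picard number one. If $k>0$, the pull-back of an ample divisor on $B$ is numerically trivial on the fibres but not on $X$. Then the Picard number, and a fortiori $b_2(X)$, is at least two. This proves (iv), and with it the statements $(*)$ and $(**)$.\qed

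\end{document}
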